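\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title[Illumination of bodies of constant width]{New exponential bounds for the illumination of convex bodies of constant width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for large $n$ the largest illumination number of a convex body of constant width in $\E^n$ lies between $1.09^n$ and $1.18^n$. The lower bound improves the base $1.026$ of A.~Arman, A.~Bondarenko and A.~Prymak and the base $1.047$ of A.~Glazyrin. The upper bound shows that O.~Schramm's base $\sqrt{3/2}$ is not optimal, and gives the same improvement in Borsuk's partition problem.
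\end{abstract}

\maketitle

\section{Introduction}

We write $\E^n$ for the Euclidean space of dimension $n$ and $\Sph^{n-1}$ for its unit sphere. A non-zero vector $\xi$ illuminates a boundary point $x$ of a convex body $K\subset\E^n$ if $x+t\xi$ is an interior point of $K$ for some $t>0$. The least number of directions that together illuminate $\partial K$ is the illumination number $I(K)$. The body has constant width $1$ if its orthogonal projection onto every line has length $1$.

O.~Schramm~\cite{Schramm} proved that $I(K)\le(\sqrt{3/2}+o(1))^n$ for every $K\subset \E^n$ of constant width, and G.~Kalai~\cite[Problem~3.3]{K} asked whether exponential growth really occurs. A.~Arman, A.~Bondarenko and A.~Prymak~\cite{ABP} showed that it does, with base $1/\cos(\pi/14)\approx1.026$. A.~Glazyrin~\cite{Gl} raised the base to about $1.047$, which is the best value known to us. We improve it further.

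\begin{theorem}\label{thm:lower}
For all sufficiently large $n$ there is a convex body $K\subset\E^n$ of constant width with
$$I(K)\ge1.09^n.$$
\end{theorem}

Let us describe the construction. If $K$ has diameter $1$ and $x,y\in K$ are at distance $1$, then any $\xi$ illuminating $x$ satisfies $\xi\cdot(y-x)>0$. So we need many vertices $x$, each with a rich set of such partners $y$. As in~\cite{ABP}, our vertices are random points of a sphere, and as in~\cite{Gl}, the partners lie on a second, concentric sphere. In those papers every vertex receives the whole base of a circular cone, which forces the cones to be narrow. We make two changes. First, we discard the partners that are too far from some other vertex, and prove that enough of them survive. Second, we build the partners from a shifted cubic lattice which stays away from its own reflection in the origin. This lets their sphere have radius larger than $1/2$. The second step was suggested by the use of the orthant in~\cite{ABNPR}.

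We fix the constants
\begin{gather*}
h=0.9,\qquad \rho^2=\tfrac14+\tfrac{h^2}{16}=0.300625,\qquad r^2=0.35765,\\
b=\tfrac12(1-r^2-\rho^2)=0.1708625,\qquad q=1.09001.
\end{gather*}
Put $\Lambda=h(\mathbb Z+\frac14)$. Let $\sigma:\R\to\R$ equal $t^2$ for $t\in\Lambda$ and be affine between consecutive points of $\Lambda$. Then
$$\Sigma(y):=\frac1n\sum_{i=1}^n\sigma(\sqrt n\,y_i)$$
is a convex function on $\E^n$, and $\Sigma(y)\ge\|y\|^2$. For $X\subset r\Sph^{n-1}$ and $\eps>0$ define
$$Y(X):=\{y\in\E^n:\ \Sigma(y)\le\rho^2-\eps,\ \ x\cdot y\ge-b\ \text{ for all }x\in X\}.$$
The geometric part of the argument is the following.

\begin{lemma}\label{lem:geom}
Let $\eps>0$ and $m=\lceil1/\eps\rceil$, and let $X\subset r\Sph^{n-1}$ satisfy $x\cdot x'\ge r^2-\frac12$ for all $x,x'\in X$. There is a body $K\subset\E^n\times\E^m$ of constant width $1$ with the following property. If $x\in X$, $y\in Y(X)$ and $x\cdot y=-b$, then $(x,0)\in\partial K$, and every $(\xi,\xi')$ illuminating $(x,0)$ satisfies $\xi\cdot(y-x)>0$.
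\end{lemma}

A suitable set $X$ is obtained at random.

\begin{lemma}\label{lem:random}
There is $\eps>0$ such that for all large $n$ one can find a finite set $X\subset r\Sph^{n-1}$ with $|X|\ge q^n/3$ for which
\begin{itemize}
\item[(a)] $x\cdot x'\ge r^2-\frac12$ for all $x,x'\in X$, and
\item[(b)] for every $\xi\in\E^n$, all but at most $(6n)^{190}$ points $x\in X$ admit $y\in Y(X)$ with $x\cdot y=-b$ and $\xi\cdot(y-x)\le0$.
\end{itemize}
\end{lemma}

The natural goal after Theorem~\ref{thm:lower} would be to reach Schramm's base $\sqrt{3/2}\approx1.2247$. Our second result shows that this is impossible.

\begin{theorem}\label{thm:upper}
For all sufficiently large $n$, every convex body $K\subset\E^n$ of constant width satisfies
$$I(K)\le1.18^n.$$
\end{theorem}

We follow Schramm in illuminating $K$ by random directions. The new ingredient is a better estimate of the probability of success. Let $\gamma$ be the standard Gaussian measure on $\E^n$.

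\begin{lemma}\label{lem:cone}
Let $n$ be sufficiently large, and let $S\subset\E^n$ be a non-empty compact set with $\|u\|^2\le1.001$ and $u\cdot u'\ge\frac12$ for all $u,u'\in S$. Then
$$\gamma\{z:\ u\cdot z<0\ \text{ for all }u\in S\}\ge e^{-0.1654n}.$$
\end{lemma}

Measures of such cones were recently studied by A.~Hall, A.~Prymak and C.~Sujsuntinukul~\cite{HPS}, who introduced a Gaussian autocorrelation method for them. In the case needed here (spherical width $2\pi/3$) their lower bound coincides with Schramm's. We use Gaussian correlations as well, but along the F\"ollmer process~\cite{F,L}.

An example from~\cite{HPS} shows that Lemma~\ref{lem:cone} is close to optimal. Let $S$ consist of the vectors $(1,w)/\sqrt2$, where $w\in\Sph^{n-2}$ has non-negative coordinates. The Gaussian tail bound shows that the measure in the lemma is then at most $2^{1-n}+(\frac{2+\sqrt2}4)^{n-1}$. Thus the base $e^{0.1654}<1.18$ cannot be replaced by anything below $4-2\sqrt2\approx1.1716$.

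Every set of diameter $1$ lies in a body $K$ of constant width $1$, and $K$ is covered by $I(K)$ smaller homothetic copies of itself, see~\cite{Schramm,K}. Hence Theorem~\ref{thm:upper} applies to Borsuk's problem: \emph{for large $n$, every bounded set of positive diameter in $\E^n$ can be divided into at most $1.18^n$ parts of smaller diameter}. The best base we know of in the literature is $\sqrt{3/2}$, due to Schramm and to J.~Bourgain and J.~Lindenstrauss~\cite{BL}; it is the one quoted in the recent papers~\cite{AKKR,T}.\footnote{The bibliography of~\cite{ABPR} lists a note entitled \emph{An improved upper bound for Borsuk's partition question}, which we have not seen.}

We do not determine the exact rate of growth of the largest illumination number. The gap between $1.09$ and $1.18$ remains open.

\section{Proofs}

The geometric lemma comes first, then the two probabilistic lemmas, and the theorems are deduced at the end.

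\begin{proof}[Proof of Lemma~\ref{lem:geom}]
For $t,t'\in\Lambda$ we have $t+t'\in h(\mathbb Z+\frac12)$, so $(t+t')^2\ge h^2/4$. In other words,
$$-2tt'\le\sigma(t)+\sigma(t')-h^2/4 .$$
Both sides are affine in each variable between consecutive points of $\Lambda$, so this holds for all real $t,t'$. Summing over the coordinates, we get
$$-2y\cdot y'\le\Sigma(y)+\Sigma(y')-h^2/4\qquad\text{for all }y,y'\in\E^n.$$

Let $e_0,\dots,e_m\in\Sph^{m-1}$ be the vertices of a regular simplex, so that $\sum e_j=0$ and $e_i\cdot e_j\ge-1/m$. Consider the points
$$\bar x=(x,0),\quad x\in X,\qquad\quad \bar y_j=\bigl(y,\sqrt{\rho^2-\|y\|^2}\,e_j\bigr),\quad y\in Y(X),\ 0\le j\le m.$$
They have norms $r$ and $\rho$ respectively, and
\begin{align*}
\|\bar x-\bar x'\|^2&=2r^2-2x\cdot x'\le1,\\
\|\bar x-\bar y_j\|^2&=r^2+\rho^2-2x\cdot y\le1,\\
\|\bar y_i-\bar y'_j\|^2&\le2\rho^2+2(\rho^2-\eps)-h^2/4+2/m\le1.
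\end{align*}
Therefore all these points lie in a body $K$ of constant width $1$, see~\cite[Thm.~54]{E}.

If $x\cdot y=-b$, then $\|\bar x-\bar y_j\|=1$ for every $j$. The interior of $K$ lies in the open unit ball centered at $\bar y_j$. So $\bar x\in\partial K$, and a vector $(\xi,\xi')$ illuminating $\bar x$ has positive inner product with each $\bar y_j-\bar x$. Averaging over $j$ gives $\xi\cdot(y-x)>0$.
\end{proof}

The proof of Lemma~\ref{lem:random} requires two estimates, the first of which is one-dimensional. Let $d(t)$ be the distance from $t\in\R$ to $\Lambda$, and set
$$\beta=r^2+b=0.5285125,\qquad D=0.301.$$

\begin{lemma}\label{lem:1d}
Let $\kappa>0$, $s=1/(2D\kappa^2)$ and $\tau=|\kappa-1|\sqrt D$, and let $g$ be a standard normal variable. For every $\mu\in\R$,
$$\frac1s\log\Ex\, e^{s\,d(\mu+\tau g)^2}\le1-2\beta\kappa+D\kappa^2-\eta(\kappa),$$
where $\eta(\kappa)=0.04$ for $\kappa\le1$ and $\eta(\kappa)=10^{-4}$ for $\kappa>1$.
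\end{lemma}

\begin{proof}
With $t=\kappa-1$ we have
$$P(t):=1-2\beta\kappa+D\kappa^2=0.243975-0.455025\,t+0.301\,t^2.$$
Since $0\le d^2\le h^2/4=0.2025$, the case $t\le0$ is clear.

Let $t>0$. By Hoeffding's lemma, the left-hand side is at most
$$\Ex\, d(\mu+\tau g)^2+\frac{sh^4}{128}\le\Ex\, d(\mu+\tau g)^2+\frac{0.00852}{(1+t)^2}.$$
Let $\mu_0$ be the midpoint of two consecutive points of $\Lambda$. The Fourier series of $d^2$ gives
\begin{equation}\label{eq:fourier}
\Ex\, d(\mu+\tau g)^2=\frac{h^2}{12}+\frac{h^2}{\pi^2}\sum_{j\ge1}\frac{e^{-2\pi^2j^2\tau^2/h^2}}{j^2}\cos\frac{2\pi j(\mu-\mu_0)}h .
\end{equation}
This is largest at $\mu=\mu_0$, where it does not exceed
$$\Ex\,(h/2-\tau|g|)^2\le0.2025-0.3939\,t+0.301\,t^2.$$
So $P(t)$ exceeds the left-hand side of the lemma by at least
$$0.0414-0.0612\,t-0.00852(1+t)^{-2}.$$
This concave function is greater than $0.001$ at $t=0$ and at $t=0.6$, which settles the range $0<t\le0.6$.

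For $t\ge0.6$, the terms with $j\ge2$ in~\eqref{eq:fourier} total at most $0.0003$ times the amplitude of the first. Hence \eqref{eq:fourier} is at most $0.0675+0.0821e^{-7.33t^2}$, and it suffices to show that
$$\Phi(t):=P(t)-0.0675-0.0821e^{-7.33t^2}-0.00852(1+t)^{-2}>10^{-4}.$$
The second derivatives of $e^{-7.33t^2}$ and $(1+t)^{-2}$ decrease on $[0.6,\infty)$, so there $\Phi''\ge\Phi''(0.6)>0.2$. Also $\Phi(0.72)>0.00017$ and $|\Phi'(0.72)|<0.0012$. By Taylor's formula, $\Phi\ge0.00017-0.0012^2/0.4>10^{-4}$.
\end{proof}

Below, $V$ is a linear subspace of $\E^n$ of dimension at most $190$, and $\Pi_V$ is the orthogonal projection onto it. If $x$ is uniform on $r\Sph^{n-1}$, then $\|\Pi_Vx\|^2/r^2$ has a beta distribution, which gives the standard bound
\begin{equation}\label{eq:cap}
\Prob(\|\Pi_Vx\|^2\ge tr^2)\le(1-t+o(1))^{n/2}\qquad\text{for fixed }0<t<1.
\end{equation}
For a unit vector $\xi\in V$ consider the compact convex set
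$$F(x,V,\xi):=\{y:\ \Sigma(y)\le\rho^2-\eps,\ \ x\cdot y=-b,\ \ \Pi_V(y-x)=-\eps\xi\}.$$
When it is non-empty, $y(x,V,\xi)$ denotes its point of least norm.

\begin{lemma}\label{lem:two}
There is $0<\eps<10^{-3}$ such that the following holds for all large $n$ and all $V,\xi$ as above. If $x,x'$ are independent and uniform on $r\Sph^{n-1}$, then
\begin{itemize}
\item[(i)] $\Prob\bigl(F(x,V,\xi)=\emptyset\bigr)\le q^{-n}$;
\item[(ii)] $\Prob\bigl(F(x,V,\xi)\ne\emptyset\text{ and }y(x,V,\xi)\cdot x'<-b\bigr)\le q^{-2n}$.
\end{itemize}
\end{lemma}

\begin{proof}
Almost surely $x\notin V$. Then the conditions $x\cdot y=-b$ and $\Pi_V(y-x)=-\eps\xi$ define a non-empty affine subspace. Let $M(x)$ be the minimum of $\Sigma$ on it. We claim that
\begin{align}
\Prob(M(x)>\rho^2-\eps)&\le(D/r^2+o(1))^{n/2},\label{eq:M1}\\
\Prob(M(x)>\rho^2-0.025)&\le(e^{0.084}D/r^2+o(1))^{n/2}.\label{eq:M2}
\end{align}
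By~\eqref{eq:cap}, in proving these we may assume that $\|x-\Pi_Vx\|^2\ge D$.

Put $\Delta(w)=\frac1n\sum_i d(\sqrt n\,w_i)^2$. The minimum of $\sigma(t)-2at$ is attained on $\Lambda$, whence
$$\min_y\,(\Sigma(y)-2w\cdot y)=\Delta(w)-\|w\|^2.$$
Since $\Sigma$ is convex and the constraints are affine, there are Lagrange multipliers $\kappa-1\in\R$ and $v\in V$ such that
\begin{align*}
M(x)&=\min_y\,\bigl(\Sigma(y)+2(\kappa-1)(x\cdot y+b)-2v\cdot(y-x+\eps\xi)\bigr)\\
&=\rho^2+\Delta(v-(\kappa-1)x)-\|v-\kappa x\|^2+2\beta\kappa-1-2\eps\, v\cdot\xi .
\end{align*}
Thus if $M(x)>\rho^2-\delta$, where $\delta\in\{\eps,0.025\}$, then
\begin{equation}\label{eq:dual}
\|v-\kappa x\|^2-\Delta(v-(\kappa-1)x)<2\beta\kappa-1+\delta+2\eps\|v\|.
\end{equation}

These multipliers are bounded. Indeed, let $a=\|v-\kappa x\|$. Then $a\ge|\kappa|\sqrt D$, so $|\kappa|\le1.83a$ and $\|v\|\le a+|\kappa|r\le2.1a$. As $\Delta\le0.2025$, inequality~\eqref{eq:dual} gives $a^2<2\beta\kappa-0.77+0.05a<2a$. Hence $a<2$, $\frac12<\kappa<4$ and $\|v\|<5$.

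Choose an $\eps$-net in this set of pairs $(\kappa,v)$, of cardinality bounded independently of $n$. On bounded sets, both sides of~\eqref{eq:dual} are Lipschitz in $(\kappa,v,x)$ with constants independent of $n$. Therefore, for $n\ge1/\eps$, there is a pair $(\kappa,v)$ in the net for which the whole segment $[(1-\frac1n)x,x]$ lies in
$$A:=\{w\in\E^n:\ \|v-\kappa w\|^2-\Delta(v-(\kappa-1)w)<R\}.$$
Here $R=2\beta\kappa-1+\delta+C\eps$, and $C$ is an absolute constant. We now fix $\eps$ with $(C+1)\eps\le10^{-4}$.

For a fixed pair $(\kappa,v)$, integration in polar coordinates shows that the segment lies in $A$ with probability at most $2\vol A/\vol B$. Here $B$ is the ball of radius $r$, and $\vol B=(2\pi er^2/n)^{n/2}e^{o(n)}$. With $s,\tau,g$ as in Lemma~\ref{lem:1d} and $\mu_i=\sqrt n\,v_i/\kappa$, we have
\begin{align*}
\vol A&\le e^{nsR}\int_{\E^n}e^{-ns\|v-\kappa w\|^2+ns\Delta(v-(\kappa-1)w)}\,dw\\
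&=e^{nsR}\Bigl(\frac{2\pi D}n\Bigr)^{n/2}\prod_{i=1}^n\Ex\, e^{s\,d(\mu_i+\tau g)^2}
\le\Bigl(\frac{2\pi eD}n\Bigr)^{n/2}e^{ns(\delta+C\eps-\eta(\kappa))}.
\end{align*}
The quantity $s(\delta+C\eps-\eta(\kappa))$ is non-positive if $\delta=\eps$ or $\kappa\le1$. In the remaining case it is at most $0.025/(2D)<0.042$. Summing over the net proves~\eqref{eq:M1} and~\eqref{eq:M2}.

Since $D/r^2<0.84161$ and $q^{-2}>0.84166$, part (i) follows from~\eqref{eq:M1}.

For (ii), note that $y=y(x,V,\xi)$ satisfies $\|y\|^2\le M(x)\le\rho^2$. We condition on $x$ and apply~\eqref{eq:cap} to $x'$ and the line spanned by $y$. We have
$$1-\frac{b^2}{r^2(\rho^2-0.025)}<0.704,\qquad 1-\frac{b^2}{r^2\rho^2}<0.729 .$$
Splitting according to whether $M(x)\le\rho^2-0.025$ and using~\eqref{eq:M2}, we bound the probability in (ii), for large $n$, by
$$0.704^{n/2}+(0.916\cdot0.729)^{n/2}.$$
This is at most $q^{-2n}$ for large $n$, because $q^{-4}>0.708$.
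\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:random}]
Take $\eps$ from Lemma~\ref{lem:two}. Let $x_1,\dots,x_N$, $N=\lfloor q^n\rfloor$, be independent and uniform on $r\Sph^{n-1}$. Let $\mathcal N$ be an $\eps$-net of $\Sph^{n-1}$ with $|\mathcal N|\le(3/\eps)^n$.

For $\xi\in\mathcal N$ and a set $J$ of at most $189$ indices, let $V$ be the span of $\xi$ and the points $x_j$, $j\in J$. Call an index $i\notin J$ \emph{empty} if $F(x_i,V,\xi)=\emptyset$. If $i\notin J$ is not empty, say that $j\notin J\cup\{i\}$ \emph{blocks} $i$ when $y(x_i,V,\xi)\cdot x_j<-b$.

Condition on the points with indices in $J$. By Lemma~\ref{lem:two} and independence, the probability of having $n$ empty indices is at most $\binom Nnq^{-n^2}\le1/n!$. Likewise, the probability of having $n$ disjoint pairs $(i,j)$ in which $j$ blocks $i$ is at most $N^{2n}q^{-2n^2}/n!\le1/n!$. There are only $e^{O(n)}$ choices of $(\xi,J)$. So with probability $1-o(1)$ neither event occurs for any of them.

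Next we use deletion, as in~\cite{ABP}. Let $c=(\frac12-r^2)/r^2$, so that $1-c^2<0.8416<q^{-2}$. By~\eqref{eq:cap}, the expected number of pairs with $x_i\cdot x_j<r^2-\frac12$ is $o(N)$. Fix an outcome with distinct points in which there are at most $N/2$ such pairs and none of the events of the previous paragraph occurs. Remove one index from each such pair. Let $\mathcal I$ be the set of remaining indices, and put $X=\{x_i:i\in\mathcal I\}$. Then $|X|\ge N/2\ge q^n/3$, and (a) holds.

Fix $\xi\in\mathcal N$. Let $T_0$ be the set of those $i\in\mathcal I$ for which no $y\in Y(X)$ satisfies both $x_i\cdot y=-b$ and $\xi\cdot(y-x_i)=-\eps$. Any such $y$ has $\|y-x_i\|^2\le\rho^2+r^2+2b=1$, so $\xi_0\cdot(y-x_i)\le0$ whenever $\|\xi_0-\xi\|\le\eps$. Hence (b) will follow once we show that $|T_0|\le(6n)^{190}$.

Suppose that this fails. Starting with $J_0=\emptyset$, we construct $T_0\supset T_1\supset\dots\supset T_{190}$ and $J_t=\{j_1,\dots,j_t\}\subset\mathcal I\setminus T_t$ with $|T_t|>(6n)^{190-t}$. Given $T_t$ and $J_t$ with $t\le189$, let $V_t$ be the subspace associated with $(\xi,J_t)$. Let $i\in T_t$ be an index that is not empty, and write $y_t(i)=y(x_i,V_t,\xi)$. For $j\in J_t$ we have $x_j\in V_t$, so by (a)
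\begin{equation}\label{eq:safe}
y_t(i)\cdot x_j=x_i\cdot x_j-\eps\,\xi\cdot x_j\ge r^2-\tfrac12-\eps>-b+0.025 .
\end{equation}
On the other hand, $y_t(i)\notin Y(X)$ because $i\in T_0$. Thus $i$ is blocked by some index of $\mathcal I\setminus J_t$.

Take a maximal family of disjoint blocking pairs in $\mathcal I\setminus J_t$. It involves fewer than $2n$ indices, and every blocking pair in $\mathcal I\setminus J_t$ contains one of them. Discard from $T_t$ these indices and the empty ones, fewer than $3n$ in all. Each remaining member of $T_t$ is blocked by an index of the family. So one such index $j_{t+1}$ blocks at least $(|T_t|-3n)/(2n)\ge|T_t|/(6n)$ members of $T_t$, and we let these form $T_{t+1}$.

Now take $i\in T_{190}$ and write $y_t=y_t(i)$, $0\le t\le189$. For $t\le188$ we have $y_t\cdot x_{j_{t+1}}<-b$, whereas \eqref{eq:safe} applies to $y_{t+1}$ and $j_{t+1}$. Therefore $\|y_{t+1}-y_t\|>0.025/r>0.04$. The point $y_{t+1}$ lies in the convex set $F(x_i,V_t,\xi)$, whose point of least norm is $y_t$. Consequently
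$$\|y_{t+1}\|^2\ge\|y_t\|^2+\|y_{t+1}-y_t\|^2>\|y_t\|^2+0.0016 .$$
This gives $\|y_{189}\|^2>0.3024>\rho^2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cone}]
Let $f(z)=\max_{u\in S}u\cdot z$. This function is convex and Lipschitz. Almost everywhere $\nabla f(z)\in S$ and $\nabla f(z)\cdot z=f(z)$. We must bound $\gamma\{f<0\}$ from below.

\emph{Tilting the measure.} For $\lambda\ge0$ consider the probability measure $d\nu=Z^{-1}e^{-\lambda f}d\gamma$, where $Z$ is the normalizing constant. The mean $\int f\,d\nu$ is continuous in $\lambda$ and non-negative at $\lambda=0$. It tends to $-\infty$ as $\lambda\to\infty$, since $f(-tu)\le-t/2$ for $u\in S$ and $t>0$. Fix $\lambda$ with $\int f\,d\nu=-2$. The relative entropy of $\nu$ with respect to $\gamma$ is then $H=2\lambda-\log Z$.

As $f$ is convex, the Brascamp--Lieb inequality~\cite{BrL} gives $\operatorname{Var}_\nu f\le\int\|\nabla f\|^2d\nu\le1.001$. By Chebyshev's inequality $\nu\{-4<f<0\}\ge\frac12$, and so
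\begin{equation}\label{eq:entropy}
\gamma\{f<0\}\ge\tfrac12Ze^{-4\lambda}=\tfrac12e^{-H-2\lambda}.
\end{equation}

\emph{The F\"ollmer process.} Let $(W_t)_{0\le t\le1}$ be a standard Brownian motion in $\E^n$ with natural filtration $(\mathcal F_t)$. Put $\varphi_t(z)=\Ex\, e^{-\lambda f(z+W_{1-t})}$, and let $B$ solve
$$dB_t=dW_t+\nabla\log\varphi_t(B_t)\,dt,\qquad B_0=0.$$
The drift is bounded, and smooth for $t<1$, so there is a unique strong solution. We use two standard consequences of Girsanov's theorem, see~\cite{F,L}. The law of $B$ has density $Z^{-1}e^{-\lambda f(B_1)}$ with respect to the Wiener measure, and $H=\frac12\int_0^1\Ex\|\nabla\log\varphi_t(B_t)\|^2dt$. The first fact shows that $B_1$ has law $\nu$ and that $\Ex[B_t\mid B_1]=tB_1$. Set
$$u=\nabla f(B_1),\qquad u_t=\Ex[u\mid\mathcal F_t],\qquad U_t=\Ex\|u_t\|^2 .$$
Then $u_t$ lies in the convex hull of $S$, so $\frac12\le U_t\le1.001$. Differentiating $\varphi_t$ under the expectation shows that the drift equals $-\lambda u_t$. Thus
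\begin{equation}\label{eq:follmer}
W_t=B_t+\lambda\int_0^tu_s\,ds,\qquad H=\frac{\lambda^2}2\int_0^1U_t\,dt .
\end{equation}
We have $\Ex\, u\cdot B_t=t\,\Ex f(B_1)=-2t$ and $\Ex\, u\cdot u_s=U_s$. Hence
\begin{equation}\label{eq:corr}
\Ex\, u\cdot W_t=\int_0^t(\lambda U_s-2)\,ds .
\end{equation}
Define
$$A_t=\frac1n\int_0^t(\lambda U_s-2)^2ds,\qquad G_t=\int_0^t(\lambda U_s-2)\,dW_s .$$
By~\eqref{eq:corr} and the It\^o isometry, $\Ex\, u_t\cdot G_t=\Ex\, u\cdot G_t=nA_t$ and $\Ex\|G_t\|^2=n^2A_t$.

\emph{Using the diameter.} Fix $t$. Let $w_k$ be the squared $L^2$ norm of the component of $u_t$ in the $k$-th Wiener chaos of $W$. Then $w_0=U_0$ and $\sum_kw_k=U_t$. Since $G_t$ belongs to the first chaos, the Cauchy--Schwarz inequality gives $w_1\ge A_t$. In particular, $U_t\ge U_0+A_t$.

For $0\le\theta\le1$, let $u_t'$ be obtained from $u_t$ by replacing $W$ with $-\theta W+\sqrt{1-\theta^2}\,W'$, where $W'$ is an independent Brownian motion. Both $u_t$ and $u_t'$ lie in the convex hull of $S$. By Mehler's formula~\cite[Ch.~4]{J},
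\begin{equation}\label{eq:mehler}
\frac12\le\Ex\, u_t\cdot u_t'=\sum_{k\ge0}(-\theta)^kw_k\le U_0-\theta A_t+\theta^2(U_t-U_0-A_t).
\end{equation}

Write $U_0=(1+p^2)/2$ with $p\ge0$. If $p=0$, then letting $\theta\to0$ in~\eqref{eq:mehler} shows that $A_t\equiv0$, and \eqref{eq:integral} below is trivial. Suppose that $p>0$. Use \eqref{eq:mehler} with $\theta=1$, and also with $\theta=p^2/A_t$ when $A_t\ge p^2$. Together with $U_t\ge U_0+A_t$, this gives $U_t\ge L(A_t)$, where
$$L(a)=\begin{cases}\frac12+\frac{p^2}2+a,&0\le a\le p^2/2,\\[2pt]
\frac12+2a,&p^2/2\le a\le p^2,\\[2pt]
\frac12+\frac{(a+p^2)^2}{2p^2},&a\ge p^2.\end{cases}$$

Let $Q(p)$ be the integral of $1/L$ over $\{a\ge0:L(a)\le1\}$. For $p\ge\frac12$ we have $L(a)\ge\max\{\frac58+a,\frac12+2a\}$, which implies $Q(p)\le Q(\frac12)$. For $p\le\frac12$, direct integration gives
\begin{align*}
Q(p)&=\frac12\log\frac{(1+2p^2)(1+4p^2)}{(1+p^2)^2}+2p\Bigl(\frac\pi4-\arctan2p\Bigr),\\
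Q'(p)&=\frac\pi2-2\arctan2p-\frac{2p^3}{(1+p^2)(1+2p^2)} .
\end{align*}
The function $Q'$ decreases on $(0,\frac12]$. Moreover, $Q'(0.44)>0$, $-0.003<Q'(0.45)<0$ and $Q(0.45)<0.32961$. Hence $Q(p)<0.3297$ for all $p>0$.

Since $L$ is continuous with slope at least $1$, the interval on which $1\le L\le1.001$ has length at most $0.001$. As $L(A_1)\le1.001$, we conclude that
\begin{equation}\label{eq:integral}
\int_0^1\frac{dA_t}{U_t}\le0.3307,
\end{equation}
because this integral is at most $\int_0^{A_1}da/L(a)\le Q(p)+0.001$.

Finally, $(\lambda U_t-2)^2/U_t\ge\lambda^2U_t-4\lambda$. So \eqref{eq:follmer} and \eqref{eq:integral} yield
$$\lambda^2/2\le2H\le0.3307n+4\lambda .$$
Therefore $\lambda=O(\sqrt n)$ and $H\le0.16535n+O(\sqrt n)$, uniformly in $S$. The lemma now follows from~\eqref{eq:entropy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take $\eps$ and $X$ from Lemma~\ref{lem:random}, and let $K\subset\E^{n+m}$ be the body given by Lemma~\ref{lem:geom}. Let $X'$ be the set of those $x\in X$ for which $x\cdot y=-b$ for some $y\in Y(X)$. By Lemma~\ref{lem:random}(b), $|X'|\ge q^n/3-(6n)^{190}$. The points $(x,0)$, $x\in X'$, lie on $\partial K$, and the two lemmas show that no direction illuminates more than $(6n)^{190}$ of them. Since $q>1.09$ and $m$ does not depend on $n$, for large $n$ we obtain
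$$I(K)\ge\frac{q^n}{3(6n)^{190}}-1\ge1.09^{n+m}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We use the covering argument of~\cite{Schramm}. Let $K$ have constant width $1$, and hence diameter $1$. If $u$ is an outer unit normal of $K$ at $x\in\partial K$, then $x-u\in K$. Also, a vector $z$ illuminates $x$ provided $u\cdot z<0$ for all such $u$.

Cover $\partial K$ by $e^{O(n)}$ non-empty compact subsets of diameter at most $10^{-4}$. Let $P$ be one of them, and let $S_P$ be the compact set of all outer unit normals at points of $P$. If $u,u'$ are normals at $x,x'\in P$, then
$$\|u-u'\|\le\|(x-u)-(x'-u')\|+\|x-x'\|\le1.0001,$$
so $u\cdot u'>0.4998$. Thus $\sqrt{1.001}\,S_P$ satisfies the assumptions of Lemma~\ref{lem:cone}. It follows that a standard Gaussian vector illuminates all of $P$ with probability at least $e^{-0.1654n}$.

Now choose $\lfloor1.18^n\rfloor$ independent Gaussian vectors. The probability that some $P$ is illuminated by none of them is at most
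$$e^{O(n)}\exp\bigl(-\lfloor1.18^n\rfloor e^{-0.1654n}\bigr).$$
Since $\log1.18>0.1655$, this is less than $1$ for large $n$.
\end{proof}

\end{document}
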